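\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coroll}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\Zb}{\overline{\ZZ}}
\newcommand{\GT}{\widehat{\mathrm{GT}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Dr}{\mathrm{Dr}}
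\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}

\title[Deformations of semisimple braided categories]{Twists and deformations of semisimple braided categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\cC$ be a semisimple balanced braided category over $\CC$, with countably many simple objects and no growth condition. We prove that $\cC$ deforms over the smallest torsion coset containing its twists. For generic twists, every maximal family with those twists is defined over the field generated by $\Qb$ and the roots of the twists. If moreover $\cC$ has no deformation fixing its twists, then its numerical invariants are rational functions of these roots with cyclotomic denominators. We deduce product formulas for quantum dimensions, and for dimensions in symmetric categories with a Casimir operator.
\end{abstract}
\maketitle
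\tableofcontents

\section{Introduction}
Let $I$ be a countable basis of a commutative ring, containing the unit $\one$, with structure constants $N_{ab}^c\in\ZZ_{\geq0}$. A \emph{categorification} of these fusion rules is a semisimple $\CC$-linear braided monoidal category with a twist (balancing), whose simple objects are labelled by $I$ and satisfy $a\otimes b\simeq\bigoplus_c N_{ab}^c\,c$. The associators, braidings and twists of categorifications are the points of an affine scheme $M$, and the twists alone give a map
\[\tau:M\to T=\GG_m^I,\qquad \cC\mapsto\theta=(\theta_a)_{a\in I}.\]
Denote its fibers by $M_\theta$. An \emph{invariant} is a regular function on $M$ which does not depend on the choice of bases, such as the trace of a pure braid on a multiplicity space. Precise definitions are in Section~\ref{sec:constants}.

When $I$ is finite and the category is rigid, two classical theorems describe this picture. The twists are roots of unity, by Vafa \cite{Va} and Anderson--Moore \cite{AM}, and there are no deformations, by Ocneanu rigidity \cite{ENO}. Etingof \cite{Et} extended the first theorem to finite tensor categories. Davidovich--Hagge--Wang \cite{DHW} studied the arithmetic of the scheme of structure constants of a modular category.

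Both theorems fail for infinite $I$, where categories come in families. Kazhdan--Wenzl \cite{KW} and Tuba--Wenzl \cite{TW} determined these families for the fusion rules of classical groups; see \cite{CGY} for recent work in type $A$ at roots of unity. The HOMFLY and Kauffman skein categories are two-parameter families of superexponential growth, and Morrison--Snyder--Thurston \cite{MST} proposed another one, quantizing Deligne's conjectural exceptional series. In these examples the parameter space is a torus, the twists are monomials, and the known quantum dimensions are ratios of products of quantum numbers. There is a classical counterpart: Deligne \cite{De1} and Cohen--de Man \cite{CdM} found that the dimension formulas of the exceptional series split into linear factors.

These features have been established by computing with prescribed fusion rules or skein relations. To our knowledge it has been open whether they follow from the axioms. For instance, could a category exist for $q=2$ and not for $q=3$, or could its invariants involve $\sqrt{q^2+1+q^{-2}}$? We answer these questions for arbitrary fusion rules.

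Two points of $T(\CC)$ \emph{have the same relations} if the same monomials take the value $1$ on them. A point $\theta$ is \emph{generic} if any multiplicatively independent $\theta_a$ are algebraically independent over $\QQ$. Let $\Lambda_\theta\subset\CC^*$ be the group of all roots of monomials in the $\theta_a$, including all roots of unity, and put
\[K_\theta=\Qb(\Lambda_\theta),\qquad A_\theta=\Qb[\Lambda_\theta]\big[(1-\xi)^{-1}:1\neq\xi\in\Lambda_\theta\big]\subset K_\theta\subset\CC.\]
We call $\cC$ \emph{isolated} if every invariant is constant on every irreducible component of $M_\theta$ through $\cC$. This holds, for example, when the fusion rules and twists determine the category up to countably many choices (Remark~\ref{rmk:countable}).

\begin{theorem}\label{thm:main}
Let $\cC$ be a categorification with twist $\theta$.
\begin{enumerate}
\item Every $\theta'$ with the same relations as $\theta$ is the twist of a categorification.
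\item $\cC$ is a specialization of a categorification $\cC'$ whose twist is generic and has the same relations as $\theta$. If $\cC$ is rigid, so is $\cC'$.
\item If $\theta$ is generic, every irreducible component of $M_\theta$ is defined over $K_\theta$.
\item If $\theta$ is generic and $\cC$ is isolated, every invariant of $\cC$ lies in $A_\theta$.
\end{enumerate}
\end{theorem}

Here ``specialization'' means that the structure constants of $\cC$ satisfy every polynomial equation over $\Qb$ satisfied by those of $\cC'$. Thus a single twist of infinite order forces a category to move in a family. This extends Vafa's theorem, which follows from (2) and Ocneanu rigidity. Parts (3) and (4) say that the only algebraic functions of the twists which arise are roots of monomials, and that poles lie on torsion cosets.

\subsection{Product formulas for dimensions}
The first consequence is a qualitative form of the Weyl dimension formula.

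\begin{coroll}[{Corollary~\ref{cor:dim}}]
Let $\cC$ be rigid and isolated, with generic twist $\theta$. Suppose that $\cC$ is generated by simple objects whose dimensions lie in $A_\theta$; this is automatic if $\cC$ has moderate growth. Then the dimension of every simple object has the form
\[\kappa\,\xi_0\prod_{i}(1-\xi_i)^{\pm1},\qquad \kappa\in\Qb^*,\quad \xi_i\in\Lambda_\theta.\]
\end{coroll}

The second consequence concerns symmetric categories. A \emph{Casimir} on a symmetric category is a function $h:I\to\CC$ which behaves like the eigenvalue of a quadratic Casimir operator (Definition~\ref{def:casimir}). It is \emph{generic} if any $\QQ$-linearly independent $h_a$ are algebraically independent.

\begin{theorem}[{Theorem~\ref{thm:casimir}, Corollary~\ref{cor:linear}}]
Every semisimple symmetric category with a Casimir is a specialization of one with a generic Casimir satisfying the same $\QQ$-linear relations.

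Suppose $(\cD,h)$ is rigid and isolated, with $h$ generic. If the dimensions of a generating set of simple objects are, up to algebraic constants, ratios of products of $\QQ$-linear forms in the $h_a$, then so is the dimension of every simple object.
\end{theorem}

\begin{remark}
Thus the factorization observed in \cite{De1,CdM} holds in all degrees for any series meeting these hypotheses. We do not prove that the exceptional series exists or is isolated. Nor do we describe the components of $M_\theta$ along which the invariants vary. Such components do occur, for example for Deligne's categories $\mathrm{Rep}(S_t)$ \cite{De2}, and only parts (1)--(3) of Theorem~\ref{thm:main} apply to them.
\end{remark}

\subsection{Outline of the proof}
We write $M$ as a limit of schemes $M_n$ of finite type over $\ZZ$. By work of Drinfeld \cite{Dr}, the Grothendieck--Teichm\"uller group permutes their points over finite rings, and raises the twists to a power $\lambda\in\widehat\ZZ^*$. This action is not algebraic, but it is enough to prove the following.

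\begin{prop}[{Proposition~\ref{prop:boolean}}]
If a constructible subset of $M_n$ is stable under this action, then its image under $\tau$ is a finite Boolean combination of torsion cosets.
\end{prop}

Parts (1), (2), and the location of the poles in (4), come from three choices of stable subset. For (3), fix a torsion coset $H$. The components of the fibers of $\tau$ define a branched cover of $H$. By counting points over finite fields, we show that its Galois closure does not change under pullback by the $p$-th power map, for infinitely many primes $p$. No nonempty branch divisor has this property.

\begin{prop}[{Proposition~\ref{prop:etale}}]
This cover of $H$ is \'etale, hence dominated by an isogeny of tori.
\end{prop}

The closest earlier arguments concern local systems. Torsion cosets are obtained from Galois symmetry by Simpson \cite{Si} and Budur--Wang \cite{BW}. Esnault--Kerz \cite{EK} use the fact that Galois conjugation raises local monodromy to a power. The passage from an empty branch divisor to a torus is as in Tran's study of rank two jump loci \cite[\S5.5]{Tr}, where ramification is excluded by Hodge weights. We exclude it by the classical principle that a Galois cover is determined by its split points. Part (3) also resembles the splitting of Hecke algebras of complex reflection groups over roots of their parameters; see \cite{Op}.

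\section{Preliminaries}
A \emph{torsion coset} in a torus is the translate of a subtorus by a torsion point. For a point $t$, let $S(t)$ be the Zariski closure of the group generated by $t$, and let $H(t)$ be the component of $S(t)$ containing $t$. Then $H(t)$ is the smallest torsion coset containing $t$. Every closed subgroup of a split torus over $\QQ$ is defined over $\QQ$.

\subsection{Structure constants}\label{sec:constants}
Enumerate $I\setminus\{\one\}=\{a_1,a_2,\dots\}$. Let $w(c)$ be the least value of $i_1+\dots+i_k$ such that $c$ occurs in $a_{i_1}\cdots a_{i_k}$, with $w(\one)=0$. The sets $I_n=\{a:w(a)\leq n\}$ are finite, and $w(c)\leq w(a)+w(b)$ whenever $N_{ab}^c\neq0$. The \emph{weight} of a tuple is the sum of the values of $w$ on its entries.

\begin{definition}
For a commutative ring $A$, put $V_{ab}^c=A^{N_{ab}^c}$. A point of $M_n(A)$ consists of units $\theta_a$ and isomorphisms
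\[R^{ab}_c:V_{ab}^c\to V_{ba}^c,\qquad F^{abc}_d:\bigoplus_e V_{ab}^e\otimes V_{ec}^d\to\bigoplus_e V_{bc}^e\otimes V_{ae}^d,\]
given for all $a$, $(a,b)$ and $(a,b,c)$ of weight at most $n$. They are trivial when an entry of the tuple is $\one$. For tuples of weight at most $n$, they satisfy the pentagon equation, the hexagon equations, and
\[R^{ba}_cR^{ab}_c=\theta_c\theta_a^{-1}\theta_b^{-1}.\]
\end{definition}

Then $M_n$ is an affine scheme of finite type over $\ZZ$, with a map $\tau:M_n\to T_n=\GG_m^{I_n}$. The complex points of $M=\varprojlim M_n$ are the categorifications with chosen bases. We use the same letter for a point and its truncations, so that $M_\theta=\varprojlim M_{n,\theta}$.

\begin{remark}\label{rmk:rees}
A point of $M_n(A)$ defines an honest $A$-linear balanced braided category. Its objects are sums of symbols $(a,j)$ with $w(a)\leq j\leq n$. The product $(a,j)\otimes(b,j')$ is $\bigoplus_cV_{ab}^c\otimes(c,j+j')$ if $j+j'\leq n$, and is zero otherwise. Hence universal constructions on braided categories apply to $M_n$.
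\end{remark}

The reductive group $G_n=\prod\mathrm{GL}(V_{ab}^c)$ acts on $M_n$ by change of basis; the product is over $a,b\neq\one$ with $(a,b)$ of weight at most $n$. Put
\[Q_n=\Spec\cO(M_{n,\QQ})^{G_n}.\]
An \emph{invariant} is an element of some $\cO(Q_n)$. For $m\geq n$ we have a map
\[\pi:M_{m,\QQ}\to T_m\times Q_n\]
whose first component is $\tau$.

A nonzero countably generated $\CC$-algebra has a $\CC$-point. We will refer to this as the countable Nullstellensatz. In particular, $M_\theta(\CC)$ is nonempty if all $M_{n,\theta}$ are.

The nilradical of a ring is the intersection of its minimal primes, and $\cO(Q_n)$ is finitely generated. Hence $\cC$ is isolated if and only if
\begin{equation}\label{eq:isolated}
\parbox{0.8\textwidth}{for every $n$ there is $m\geq n$ such that $M_{m,\theta}\to Q_n$ is constant on every irreducible component through $\cC$.}
\end{equation}
Indeed, both say that $f-f(\cC)$ is nilpotent in the local ring of $M_\theta$ at $\cC$, for every invariant $f$.

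\subsection{Duals and dimensions}\label{sec:duals}
Suppose that the fusion rules have a rigid categorification. For each $a$ there is then a unique $a^*$ with $N_{aa^*}^{\one}\neq0$, and this multiplicity is $1$. In any categorification, the chosen bases give morphisms $i_a:\one\to a\otimes a^*$ and $e_a:a^*\otimes a\to\one$. Write $\beta$ for the braiding, and put
\[e_a'=e_a\beta_{a,a^*}(\theta_a\otimes1),\qquad l_a=e_a'i_a,\qquad z_a=(1\otimes e_a)(i_a\otimes1).\]
Here $l_a$ is an invertible function on $M$, and $z_a$ is an entry of an associator. The object $a$ has a dual if and only if $z_a\neq0$ (see \cite[Lemma 2.1]{EP}), and then
\[\dim a=l_a/z_a.\]
A change of bases rescales $i_a$ and $e_a$, so $z_a/l_a$ is an invariant.

\begin{remark}\label{rmk:countable}
Suppose $\cC$ is not isolated. Then some invariant $f$ is nonconstant on a component $\Spec B$ through $\cC$, where $B$ is a countably generated domain. If $\cC$ is rigid, we invert all the $z_a$ in $B$. The elements $(f-\kappa)^{-1}$, $\kappa\in\CC$, are linearly independent, so only countably many lie in $B$. By the countable Nullstellensatz, $f$ takes uncountably many values. Hence there are uncountably many inequivalent categorifications with twist $\theta$, which may be taken rigid if $\cC$ is.
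\end{remark}

\subsection{The Grothendieck--Teichm\"uller action}
In a braided category with associator $\alpha$, let $D_{X,Y}=\beta_{Y,X}\beta_{X,Y}$. On $(X\otimes Y)\otimes Z$ put $D_{12}=D_{X,Y}\otimes1$ and $D_{23}=\alpha^{-1}(1\otimes D_{Y,Z})\alpha$.

\begin{theorem}[{\cite[\S4]{Dr}, \cite{Ih}}]\label{thm:GT}
There is a group $\GT$ of pairs $g=(\lambda,\varphi)$, with $\lambda\in\widehat\ZZ^*$ and $\varphi$ in the closed commutator subgroup of the free profinite group on two generators, with the following properties.
\begin{enumerate}
\item It acts on the braided monoidal structures on a category with finite automorphism groups. It keeps the tensor product functor, and makes the substitutions
\begin{equation}\label{eq:GT}
\beta\mapsto\beta D^{(\lambda-1)/2},\qquad \alpha\mapsto\alpha\,\varphi(D_{12},D_{23}).
\end{equation}
\item There is a homomorphism $\mathrm{Gal}(\Qb/\QQ)\to\GT$ for which $\lambda$ is the cyclotomic character. In particular, every $\lambda\in\widehat\ZZ^*$ occurs.
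\end{enumerate}
\end{theorem}

The new double braiding is $D^\lambda$, so $\theta^\lambda$ is a twist for the new structure. By Remark~\ref{rmk:rees}, each $g$ gives a bijection of $M_n(A)$ for every finite ring $A$. It is functorial in $A$, is compatible with truncation, and satisfies
\begin{equation}\label{eq:power}
\tau(gx)=\tau(x)^\lambda.
\end{equation}
Passing to limits, $\GT$ acts on $M_n(\cO_L)$ for every finite extension $L/\QQ_\ell$, hence on $M_n(\Zb_\ell)$. It preserves congruences modulo every power of $\ell$, so it acts by homeomorphisms.

\begin{lemma}\label{lem:equiv}
Let $x,x'\in M_m(\Zb_\ell)$ and $g\in\GT$. Then $\pi(x)=\pi(x')$ if and only if $\pi(gx)=\pi(gx')$.
\end{lemma}
\begin{proof}
It is enough to prove one direction, and by \eqref{eq:power} we may truncate and assume $m=n$. Two points have the same image in $Q_n$ exactly when their orbit closures meet. By the Hilbert--Mumford criterion \cite{Ke}, there are cocharacters $\mu,\mu'$ of $G_n$ such that the limits
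\[x_0=\lim_{s\to0}\mu(s)x,\qquad x_0'=\lim_{s\to0}\mu'(s)x'\]
exist and lie in the same orbit. All of this is defined over a finite extension $L/\QQ_\ell$.

The formulas \eqref{eq:GT} make sense for any matrices over $L$ such that the twists are units and each pair $D_{12},D_{23}$ generates a relatively compact group. They commute with $G_n(L)$.

The cocharacter $\mu$ defines a filtration on each $V_{ab}^c$. The existence of the limit means that the matrices $F$ and $R$ of $x$ are filtered isomorphisms, and $x_0$ is their associated graded. Thus each pair $D_{12},D_{23}$ lies in a compact subgroup of the stabilizer of a filtration. Taking the associated graded is a continuous homomorphism on this stabilizer, so it commutes with profinite words. It follows that $gx_0$ is defined and equals $\lim_{s\to0}\mu(s)gx$.

The same holds for $x'$. Since $gx_0$ and $gx_0'$ lie in the same orbit, the orbit closures of $gx$ and $gx'$ meet.
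\end{proof}

\subsection{Valued fields}\label{sec:valued}
Let $\Omega$ be $\Qb_\ell$ or the field of complex Puiseux series. We give the $\Omega$-points of a variety the valuation topology, and use two standard facts. A nonempty open subset of an irreducible variety is Zariski dense. A smooth morphism is open on $\Omega$-points.

\section{Twists and torsion cosets}
\subsection{Stable subsets}
Let $M_n^{(\nu)}$ be the $\nu$-fold fiber power of $M_n$ over $T_n$, with the diagonal action of $\GT$.

\begin{definition}
A constructible subset $Y\subseteq M^{(\nu)}_{n,\QQ}$ is \emph{stable} if, for every prime $\ell$, the set $Y(\Qb_\ell)\cap M_n^{(\nu)}(\Zb_\ell)$ is preserved by $\GT$.
\end{definition}

\begin{prop}\label{prop:boolean}
If $Y$ is stable, then $E=\tau(Y)$ is a finite Boolean combination of torsion cosets. In particular, whether a point $t$ lies in $E$ depends only on $H(t)$.
\end{prop}
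\begin{proof}
The set $E$ is constructible and defined over $\QQ$. By noetherian induction, there is $\delta$ such that every point of $E$ over a number field lifts to $Y$ over an extension of degree at most $\delta$. Fix a number field $K$ and $t\in T_n(K)$.

\begin{claim}
If $p$ is a prime with $p-1>\delta[K:\QQ]$, then $t\in E$ if and only if $t^p\in E$.
\end{claim}
\begin{proof}[Proof of Claim]
Suppose that one of the two points lifts to $y\in Y(K')$ with $[K':K]\leq\delta$. The field $K'$ has no primitive $p$-th root of unity. By the Chebotarev theorem, it has infinitely many places $v$ whose residue field has cardinality $\not\equiv1\pmod p$. Choose one, prime to $p$, at which $y$ is integral and the coordinates of $t$ are units.

The profinite group $T_n(\cO_v)$ has order prime to $p$. Let $\lambda\in\widehat\ZZ^*$ be equal to $1$ in $\ZZ_p$ and to $p$ in all other factors. Then $t^\lambda=t^p$. Choose $g\in\GT$ over $\lambda$. One of $gy$ and $g^{-1}y$ is a lift to $Y$ of the other point.
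\end{proof}

Let $N$ be the number of components of $S(t)$. The points $t^j$ with $j\equiv1\pmod N$ lie in $H(t)$, and those with $j$ in any infinite subprogression are Zariski dense in it. By the Skolem--Mahler--Lech theorem \cite{Le}, a proper closed subset of $H(t)$ contains $t^j$ for only finitely many such $j$. Now apply the claim to a large prime $p\equiv1\pmod N$. We obtain, for every algebraic point $t$,
\begin{equation}\label{eq:star}
t\in E\iff E\text{ contains a dense open subset of }H(t).
\end{equation}

Any constructible set $E$ over $\Qb$ satisfying \eqref{eq:star} has the required form. Indeed, its closure $\overline E$ contains $H(t)$ for all $t\in E(\Qb)$, so torsion points are dense in $\overline E$. By Laurent's theorem \cite{La}, $\overline E$ is a finite union of torsion cosets. Hence $\overline E$ satisfies \eqref{eq:star}, and so does $\overline E\setminus E$. The latter has smaller dimension, and we conclude by induction.
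\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Let $t,t'\in T_n(\CC)$ be the truncations of $\theta,\theta'$. Then $S(t)=S(t')$, and both $H(t)$ and $H(t')$ generate its cyclic group of components. Hence they are conjugate under $\mathrm{Gal}(\Qb/\QQ)$. The set $\tau(M_{n,\QQ})$ is defined over $\QQ$ and contains $t$, so by Proposition~\ref{prop:boolean} it contains $t'$. This holds for all $n$, and the countable Nullstellensatz gives a point of $M_{\theta'}$.
\end{proof}

\subsection{Vertical and mobile components}
Fix $m\geq n$ and a closed subgroup $S\subseteq T_m$, and put $M_S=\tau^{-1}(S)\subseteq M_{m,\QQ}$. We do not know whether $\GT$ permutes the irreducible components of $M_S$. It will be enough to treat two classes of components.

\begin{definition}
A geometric irreducible component $Z$ of $M_S$ is \emph{vertical} if $\dim\tau(Z)<\dim S$. It is \emph{mobile} if $\dim\pi(Z)>\dim\tau(Z)$.
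\end{definition}

\begin{lemma}\label{lem:components}
The union of the vertical components is stable, and so is the union of the mobile components.
\end{lemma}
\begin{proof}
Both unions are defined over $\QQ$. Give each component $Z$ its reduced structure. Choose a smooth dense open $Z^\circ\subseteq Z$, disjoint from the other components, on which $\tau$ and $\pi$ have constant rank. Let $\cU\subseteq M_S(\Qb_\ell)$ be open. If $\cU$ meets $Z$, then it meets $Z^\circ$. From Section~\ref{sec:valued} we get:
\begin{itemize}
\item $\cU$ meets only vertical components if and only if $\tau(\cU)$ has empty interior in $S(\Qb_\ell)$;
\item $\cU$ meets only mobile components if and only if it has no nonempty open subset on which $\pi$ is locally constant along the fibers of $\tau$.
\end{itemize}
Each of our two unions is the closure of the union of the corresponding sets $\cU$.

These descriptions are local, so they hold inside the open and closed set of integral points. They use only the topology, the map $\tau$, and the relation $\pi(x)=\pi(x')$. The map $t\mapsto t^\lambda$ is a homeomorphism of $S(\Zb_\ell)$. Thus $\GT$ respects all three, by \eqref{eq:power} and Lemma~\ref{lem:equiv}.
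\end{proof}

\begin{prop}\label{prop:dominant}
Let $x\in M_m(\CC)$ and $H=H(\tau(x))$. Every irreducible component of $\tau^{-1}(H)$ through $x$ dominates $H$.
\end{prop}
\begin{proof}
Take $S=S(\tau(x))$, and let $V$ be the union of the vertical components of $M_S$. By Lemma~\ref{lem:components} and Proposition~\ref{prop:boolean}, the closure of $\tau(V)$ is a finite union of torsion cosets. These have dimension less than $\dim H$, so none contains $\tau(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Let $H_m\subseteq T_m$ be the smallest torsion coset containing the truncation of $\theta$, and let $H=\varprojlim H_m$, an integral scheme over $\Qb$. Let $B$ be the local ring of $\tau^{-1}(H)\subseteq M_{\Qb}$ at the scheme-theoretic point underlying $\cC$.

By Proposition~\ref{prop:dominant}, $\cO(H_m)$ injects into the corresponding local ring at level $m$. Passing to the colimit, $\cO(H)\to B$ is injective. Hence $B$ has a prime ideal which meets $\cO(H)$ only in $0$. Its residue field is countable, so it embeds in $\CC$ over $\Qb$.

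This gives a categorification $\cC'$ specializing to $\cC$, whose twist is a $\Qb$-generic point of $H$. Such a twist is generic and has the same relations as $\theta$. Finally, if $z_a\neq0$ at $\cC$, then $z_a\neq0$ at $\cC'$.
\end{proof}

\section{\'Etaleness over a torsion coset}
Let $H=\zeta T'\subseteq T_n$ be a torsion coset of dimension $r$, where $\zeta$ has order $N$. Choose a number field $K$ over which $\zeta$ is defined. For $p\equiv1\pmod N$, the power map $[p]$ preserves $H$, and corresponds to the $p$-th power map of $T'$.

The absolute Galois group of $K(H)$ permutes the geometric irreducible components of the generic fiber of $\tau^{-1}(H)\to H$. Let $L/K(H)$ be the finite Galois extension cut out by this action. After enlarging $K$, we may assume that $K$ is algebraically closed in $L$. Put $\Gamma=\mathrm{Gal}(L/K(H))$.

\begin{prop}\label{prop:etale}
The normalization of $H$ in $L$ is \'etale over $H$.
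\end{prop}
\begin{proof}
We may assume $r>0$. Spread out over $\cO_K$ \cite[\S9]{EGA}. We get a dense open subset $U$ of the model of $H$, and a $\Gamma$-torsor $Y\to U$ with function field $L$, with the following property. The geometric components of the generic fiber of $\tau$ specialize bijectively to those of every fiber $M_{n,t}$ over $U$, preserving dimensions.

For a finite field $k$ and $t\in U(k)$, Frobenius acts on these components through its class in $\Gamma$. Hence $t$ splits completely in $Y$ if and only if Frobenius fixes every component of $M_{n,t}$.

Let $p\equiv1\pmod N$ be a prime such that $p\nmid|\Gamma|$ and $K$ has no primitive $p$-th root of unity. Put $U'=U\cap[p]^{-1}U$. Let $k$ run over the residue fields of $\cO_K$ with $|k|\not\equiv1\pmod p$. There are infinitely many.

\begin{claim}
If $|k|$ is large and $t\in U'(k)$, then $t$ splits completely in $Y$ if and only if $t^p$ does.
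\end{claim}
\begin{proof}[Proof of Claim]
Choose $g\in\GT$ with $\lambda\equiv p\pmod{|k|-1}$. It gives bijections
\[M_{n,t}(A)\to M_{n,t^p}(A),\]
functorial in the finite $k$-algebra $A$. Taking $A$ local with residue field $k$, we see that the complete local rings of these fibers at $x\in M_{n,t}(k)$ and at $gx$ are isomorphic. So for each $d$, the two fibers have the same number of $k$-points of local dimension $d$.

By the Lang--Weil estimates \cite{LW}, this number is
\[c_d(t)|k|^d+O(|k|^{d-1/2}),\]
where $c_d(t)$ counts the $d$-dimensional geometric components of $M_{n,t}$ fixed by Frobenius. The implied constant depends only on $M_n$. Thus $c_d(t)=c_d(t^p)$ for all $d$ once $|k|$ is large. The two fibers have the same total number of components, so the claim follows.
\end{proof}

Restrict to $U'$, and let $Y'=[p]^*Y$. The cover $Y$ is geometrically connected over $K$. So is $Y'$, because the degree of $[p]$ is prime to $|\Gamma|$. Let $\Gamma'\subseteq\Gamma\times\Gamma$ be the geometric monodromy group of
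\[P=Y\times_{U'}Y'.\]
It surjects onto both factors, and $P$ has $|\Gamma|^2/|\Gamma'|$ geometric components, in characteristic zero and at almost all places.

By the claim, every point of $Y(k)$ has $|\Gamma|$ lifts to $P(k)$. Lang--Weil now gives
\[|\Gamma|\,|k|^r(1+o(1))=|P(k)|\leq\frac{|\Gamma|^2}{|\Gamma'|}\,|k|^r(1+o(1)).\]
Hence $|\Gamma'|\leq|\Gamma|$, and both projections $\Gamma'\to\Gamma$ are isomorphisms. In other words, $Y$ and $Y'$ define the same extension of $\Qb(H)$.

Let $\Delta\subset H_{\Qb}$ be the branch divisor of this extension. Since $[p]$ is \'etale, we get $[p]^{-1}\Delta=\Delta$. So $\Delta$ is invariant under translation by $T'[p]$. This holds for infinitely many $p$, and the union of the groups $T'[p]$ is Zariski dense in $T'$. Therefore $\Delta$ is empty, and purity of the branch locus finishes the proof.
\end{proof}

\begin{coroll}\label{cor:kummer}
If $\theta$ is generic, every irreducible component of $M_{n,\theta}$ is defined over $K_\theta$.
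\end{coroll}
\begin{proof}
The truncation $t$ of $\theta$ is a $\Qb$-generic point of $H=H(t)$, so $M_{n,\theta}$ is a geometric generic fiber over $H$. A connected finite \'etale cover of a torus over $\Qb$ is dominated by a power map. By Proposition~\ref{prop:etale}, $L$ therefore lies in the field obtained from $\Qb(H)$ by adjoining roots of monomials. That field is contained in $K_\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Let $\mathfrak p$ be a minimal prime of $\cO(M_\theta)$, and $u\in\mathfrak p$. Then $su^j=0$ for some $j$ and some $s\notin\mathfrak p$. This equation already holds on some $M_{n,\theta}$.

Let $Z$ be a component of $M_{n,\theta}$ containing the image of $V(\mathfrak p)$. Since $s$ does not vanish identically on $Z$, the function $u$ does. By Corollary~\ref{cor:kummer}, $u$ is a linear combination of functions defined over $K_\theta$ which vanish on $Z$. These lie in $\mathfrak p$. Hence $\mathfrak p$ is spanned by functions defined over $K_\theta$.
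\end{proof}

\section{Isolated categories}
In this section $\cC$ is isolated and its twist $\theta$ is generic.

\subsection{Poles of invariants}
\begin{proof}[Proof of Theorem~\ref{thm:main}(4)]
Let $f\in\cO(Q_n)$, and choose $m$ as in \eqref{eq:isolated}. Then $f$ is constant on a component of $M_{m,\theta}$ through $\cC$. By Corollary~\ref{cor:kummer}, $f(\cC)\in K_\theta$. More precisely, let $t\in T_m(\CC)$ be the truncation of $\theta$, and put $S=S(t)$ and $H=H(t)$. Then $f(\cC)$ is a rational function over $\Qb$ on a torus $\widetilde H$ which is finite \'etale over $H$. It remains to locate its poles.

Let $W\subseteq M_S$ be the complement of the vertical and the mobile components. It is open, and it is stable by Lemma~\ref{lem:components}.

\begin{claim}
The truncation of $\cC$ lies in $W$.
\end{claim}
\begin{proof}[Proof of Claim]
Let $Z$ be a component of $M_S$ through $\cC$. It dominates $H$, and $Z_t$ is its geometric generic fiber. The components of $Z_t$ are conjugate over $\Qb(H)$. One of them passes through $\cC$, and $\pi$ is constant on it by \eqref{eq:isolated}. Hence $\pi(Z_t)$ is finite, and $Z$ is not mobile.
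\end{proof}

Let $Y\subseteq H\times Q_n$ be the reduced closure of $\pi(W\cap\tau^{-1}(H))$. Every component of $Y$ is dominant and generically finite over $H$. Let $\nu$ be the degree of $Y\to H$. By Lemma~\ref{lem:equiv}, the set
\[\big\{(x_1,\dots,x_\nu)\in M_m^{(\nu)}:\ x_i\in W,\ \ \pi(x_i)\neq\pi(x_j)\text{ for }i\neq j\big\}\]
is stable. Its image $E$ under $\tau$ contains the generic point of $H$. By Proposition~\ref{prop:boolean}, $E$ contains every point $t'$ with $H(t')=H$.

Let $D\subset H_{\Qb}$ be a prime divisor which is not a torsion coset, with local ring $\cO_D=\cO_{H,D}$. The generic point of $D$ lies in $E$. The base change $Y_D\to\Spec\cO_D$ of $Y$ is affine and flat with finite generic fiber, hence quasi-finite. By Zariski's main theorem, $Y_D$ is a dense open subscheme of a finite flat $\cO_D$-scheme $\overline Y_D$ of degree $\nu$.

The special fiber of $\overline Y_D$ has at most $\nu$ geometric points, while that of $Y_D$ has at least $\nu$. So $Y_D=\overline Y_D$. By the claim, $\pi(\cC)$ lies in the generic fiber of $Y$. It follows that $f(\cC)$ is integral over $\cO_D$.

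Thus every pole of $f(\cC)$ on $\widetilde H$ lies over a torsion coset, and is itself a torsion coset. Such a divisor has an equation $1-\xi=0$ with $\xi\in\Lambda_\theta$. Hence $f(\cC)\in A_\theta$.
\end{proof}

\subsection{Quantum dimensions}
A set of simple objects \emph{generates} $\cC$ if every simple object occurs in a tensor product of its members. As in \cite{EP}, $\cC$ has \emph{moderate growth} if for every simple $a$ there is $j$ with $\dim\End(a^{\otimes j})<j!$.

\begin{coroll}\label{cor:dim}
Suppose that $\cC$ is rigid. Then $(\dim a)^{-1}\in A_\theta$ for all $a\in I$. Suppose also that $\dim a\in A_\theta$ for all $a$ in a generating set, or that $\cC$ has moderate growth. Then every $\dim a$ has the form
\[\kappa\,\xi_0\prod_i(1-\xi_i)^{\pm1},\qquad\kappa\in\Qb^*,\quad\xi_i\in\Lambda_\theta.\]
\end{coroll}
\begin{proof}
The first statement is Theorem~\ref{thm:main}(4) for the invariant $z_a/l_a$.

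Let $c$ occur in $a\otimes b$, and let $p_c\in\End(a\otimes b)$ be the isotypic projection. The function
\[P_{ab}^c=(l_al_b)^{-1}\,e_a'(1\otimes e_b'\otimes1)(p_c\otimes1\otimes1)(1\otimes i_b\otimes1)i_a\]
is regular on $M$. It does not change when $i_a,e_a,i_b,e_b$ are rescaled, so it is an invariant. Computing the quantum trace of $p_c$ gives
\begin{equation}\label{eq:trace}
N_{ab}^c\dim c=P_{ab}^c(\cC)\,\dim a\,\dim b.
\end{equation}
So if the dimensions of a generating set lie in $A_\theta$, then all dimensions do.

Moderate growth depends only on the fusion rules. If it holds, every categorification is rigid by Etingof--Penneys \cite[Theorem 1.1]{EP}, so $z_a$ has no zero on $M(\CC)$. By the countable Nullstellensatz, $z_a$ is invertible on $M_{n,\QQ}$ for large $n$. Then $l_a/z_a$ is itself an invariant, and again $\dim a\in A_\theta$.

In both cases $\dim a$ is a unit of $A_\theta$. Since $\theta$ is generic, $\Qb[\Lambda_\theta]$ is a directed union of Laurent polynomial rings. In each of them, the irreducible factors of a binomial $1-\xi$ are binomials of the same kind. By unique factorization, the units of $A_\theta$ have the stated form.
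\end{proof}

\section{Symmetric categories with a Casimir}
A symmetric categorification is a point of $M$ with $\theta=1$. A function $h:I\to\CC$ defines a natural endomorphism $h_X$ of every object $X$.

\begin{definition}\label{def:casimir}
The function $h$ is a \emph{Casimir} on a symmetric categorification $\cD$ if
\[\omega_{X,Y}=h_{X\otimes Y}-h_X\otimes1-1\otimes h_Y\]
is an infinitesimal braiding. That is, $\omega_{X\otimes Y,Z}=\omega_{X,Z}+\omega_{Y,Z}$ as endomorphisms of $X\otimes Y\otimes Z$.
\end{definition}

The basic example is the quadratic Casimir operator of a metric Lie algebra. Truncations of pairs $(\cD,h)$ form a closed subscheme
\[M_n^{\inf}\subseteq\tau^{-1}(1)\times\mathbb A^{I_n},\]
which is preserved by rescaling $h$. We call $(\cD,h)$ \emph{isolated} if \eqref{eq:isolated} holds for the fibers $M^{\inf}_{m,h}$. Let $L_h\subset\CC$ be the $\QQ$-span of the $h_a$, and put
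\[B_h=\Qb[L_h]\big[u^{-1}:0\neq u\in L_h\big].\]

\subsection{Quantization}
Let $\Omega$ be the field of complex Puiseux series in $\hbar$, with valuation ring $\cO$. It is isomorphic to $\CC$ over $\Qb$, so the previous sections apply to it.

Fix a Drinfeld associator $\Phi$. By \cite[\S5]{Dr} (see also \cite{BN}), the substitutions
\[\alpha\mapsto\alpha\,\Phi(\omega_{12},\omega_{23}),\qquad \beta\mapsto\beta e^{\omega/2},\qquad\theta=e^h\]
identify symmetric structures carrying a topologically nilpotent infinitesimal braiding with braided structures whose double braiding is congruent to $1$. The inverse is also given by universal power series. Using Remark~\ref{rmk:rees}, we obtain homeomorphisms
\[\Dr:\{(x,h')\in M_n^{\inf}(\cO):h'\equiv0\}\xrightarrow{\ \simeq\ }\{y\in M_n(\cO):\tau(y)\equiv1\},\]
compatible with truncation, such that $\Dr(x,h')\equiv x$. All congruences are modulo the maximal ideal.

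If $x$ and $x'$ have the same image in $Q_n$, then so do $\Dr(x,h')$ and $\Dr(x',h')$. The proof is that of Lemma~\ref{lem:equiv}, since a convergent series in filtered operators commutes with passage to the associated graded.

\subsection{Linear factors}
\begin{theorem}\label{thm:casimir}
Let $\cD$ be a symmetric categorification with a Casimir $h$.
\begin{enumerate}
\item $(\cD,h)$ is a specialization of a pair $(\cD',h')$, where $h'$ is generic and satisfies the same $\QQ$-linear relations as $h$.
\item If $(\cD,h)$ is isolated, every invariant of $\cD$ lies in $B_h$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\cC=\Dr(\cD,\hbar h)$, a categorification over $\Omega$ with twist $\theta=e^{\hbar h}$. The series $e^{\hbar u}$, $u\in\CC$, are linearly independent over $\CC$, so $\theta$ is generic. Let $\mathfrak h_m$ be the smallest rational subspace of $\mathbb A^{I_m}$ containing the truncation of $h$. The smallest torsion coset containing the truncation of $\theta$ is the subtorus $H_m$ with Lie algebra $\mathfrak h_m$.

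(1) By Proposition~\ref{prop:dominant}, every neighborhood of $\cC$ in $\tau^{-1}(H_m)(\Omega)$ has an image with nonempty interior in $H_m(\Omega)$. Apply $\Dr^{-1}$ and divide the Casimir by $\hbar$. We find that every neighborhood of $(\cD,h)$, in the part of $M_m^{\inf}(\Omega)$ over $\mathfrak h_m$, has an image with nonempty interior in $\mathfrak h_m(\Omega)$. So some component of this part through $(\cD,h)$ dominates $\mathfrak h_m$.

Therefore $\cO(\mathfrak h_m)$ injects into the local ring at $(\cD,h)$, for every $m$. We conclude as in the proof of Theorem~\ref{thm:main}(2).

(2) Given $n$, choose $m$ as in \eqref{eq:isolated} for $(\cD,h)$. A point of $M_{m,\theta}(\Omega)$ close to $\cC$ has the form $\Dr(x,\hbar h)$, with $x\in M^{\inf}_{m,h}(\Omega)$ close to $\cD$. Such an $x$ has the same image in $Q_n$ as $\cD$. Hence $M_{m,\theta}\to Q_n$ is constant near $\cC$, and so on every component through $\cC$. Thus $\cC$ is isolated.

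By Theorem~\ref{thm:main}(4), every invariant $f$ satisfies
\[f(\cC)=\frac{P}{\prod_i(1-\zeta_ie^{\hbar u_i})}.\]
Here the $\zeta_i$ are roots of unity, $u_i\in L_h$, and $P$ is a $\Qb$-linear combination of series $e^{\hbar u}$ with $u\in L_h$. All coefficients of $P$ lie in $\Qb[L_h]$. The leading term of a factor of the denominator is either $1-\zeta_i\in\Qb^*$, or $-\hbar u_i$ with $u_i\neq0$. Hence the constant term of $f(\cC)$ lies in $B_h$. This constant term is $f(\cD)$.
\end{proof}

\begin{coroll}\label{cor:linear}
Let $(\cD,h)$ be rigid and isolated, with $h$ generic. If $\dim a\in B_h$ for all $a$ in a generating set, then every simple object has dimension
\[\kappa\prod_iu_i^{\pm1},\qquad\kappa\in\Qb^*,\quad 0\neq u_i\in L_h.\]
\end{coroll}
\begin{proof}
By Theorem~\ref{thm:casimir}(2), the invariants $z_a/l_a$ and $P_{ab}^c$ take values in $B_h$ at $\cD$. By \eqref{eq:trace}, every dimension is then a unit of $B_h$. Since $h$ is generic, $B_h$ is a polynomial ring over $\Qb$ with the nonzero rational linear forms inverted. Its units have the stated form.
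\end{proof}

\end{document}
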